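\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{xspace}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SI}{\textsc{Subgraph Isomorphism}\xspace}
\newcommand{\MC}{\textsc{Multicolored Clique}\xspace}
\newcommand{\BB}{\textsc{Balanced Biclique}\xspace}
\newcommand{\defproblem}[3]{\par\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
#1\\ \textbf{Input:} #2\\ \textbf{Question:} #3\end{minipage}}\par\medskip}

\title{Subgraph Isomorphism Is Hard for All Highly Connected Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

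\begin{document}
\maketitle

\begin{abstract}
In the Subgraph Isomorphism problem one looks for a copy of a pattern graph $G$ in a host graph $H$.
Its superexponential lower bounds were derived from the Exponential Time Hypothesis, whose refutation was announced in October 2026.
Hardness based on $\mathrm{FPT}\neq\mathrm{W}[1]$ is unaffected, but we do not know which patterns it applies to.
Grohe [JACM'07] conjectured that it applies to every class of patterns of unbounded treewidth.
For bipartite patterns this has been verified only for particular families, such as bicliques, grids and walls.

We prove the conjecture, under randomized reductions, for every class of unbounded vertex connectivity.
Examples are hypercubes and, more generally, vertex-transitive graphs of unbounded degree.
A single reduction handles all these patterns: it is W[1]-hard to tell graphs containing $K_m$ from graphs with no $c$-connected subgraph on $m$ vertices, however slowly $c$ grows with $m$.
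The same construction shows that approximating Balanced Biclique within any constant factor is W[1]-hard under randomized reductions.

Our hosts are orthogonality graphs over a finite field, thinned by random polynomials.
We show that each of their small highly connected subgraphs lies in one isotropic subspace.
We then arrange that such a subspace encodes one assignment, and that it can hold $m$ vertices only if this assignment is a solution.
\end{abstract}

\section{Introduction}

Searching for a copy of one graph inside another is among the oldest tasks in graph algorithms.

\defproblem{\SI}{a pattern graph $G$ and a host graph $H$.}{can $V(G)$ be mapped injectively to $V(H)$ so that edges go to edges?}

The difficulty of this task depends on the shape of the pattern.
Suppose that $G$ comes from a fixed class of graphs, and take $m=|V(G)|$ as the parameter.
\begin{itemize}
\item For paths, trees and all other classes of bounded treewidth, color coding solves the problem in time $2^{\Oh(m)}|V(H)|^{\Oh(1)}$~\cite{ayz}.
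\item For cliques the problem is W[1]-hard~\cite{df}. The same holds whenever the homomorphic cores of the patterns have unbounded treewidth~\cite{grohe}.
\item For bicliques, W[1]-hardness was a long-standing question, settled by Lin~\cite{lin-biclique}.
\item For grids and walls it was proved by Chen, Grohe and Lin~\cite{cgl}.
\end{itemize}

Cygan, Pachocki and Soca\l{}a~\cite{cps} studied unrestricted patterns.
Assuming the Exponential Time Hypothesis (ETH), they ruled out time $2^{\Oh(n)}$ on $n$-vertex instances, and the bound was soon raised to $n^{\Omega(n)}$~\cite{tight}.
Two recent preprints refute ETH~\cite{openai,claude}, and the proposed replacement is too coarse to separate $2^{\Oh(n)}$ from $n^{\Oh(n)}$~\cite{sh}.
The assumption $\mathrm{FPT}\ne\mathrm{W}[1]$ still stands, so it has become more pressing to know which patterns are hard under it.

Grohe~\cite{grohe} conjectured that the first item above describes all the tractable cases: \SI should be W[1]-hard for every recursively enumerable class of patterns of unbounded treewidth.
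This is true if every pattern vertex has its own color, which the embedding must respect~\cite{grohe,marx}.
The counting version is also fully classified~\cite{cm}.
The obstacle in the decision version is removing the colors.
In~\cite{cps} this is done by attaching gadgets to both graphs, which is impossible when the pattern is prescribed.
If the colors are simply forgotten, a bipartite pattern may fit between two color classes and avoid the rest of the construction.

\paragraph{Our results and techniques}

We prove the conjecture, under randomized reductions, for all highly connected patterns.
A small fraction of badly connected vertices does no harm.
Call $G$ \emph{nearly $c$-connected} if it has a $c$-connected subgraph on at least $(1-1/c)m$ vertices, where $m$ is the number of vertices in a largest component of $G$.

\begin{theorem}\label{thm:main}
Let $\mathcal G$ be a recursively enumerable class of graphs that contains a nearly $c$-connected graph for every $c$.
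Then \SI with patterns from $\mathcal G$ is W[1]-hard under randomized reductions.
In particular, this holds if $\mathcal G$ has unbounded vertex connectivity.
\end{theorem}

The theorem assumes nothing about the density, girth or chromatic number of the patterns.
Besides bicliques, it covers hypercubes, incidence graphs of projective planes and half graphs.
It also covers every recursively enumerable class of vertex-transitive graphs of unbounded degree, because a connected vertex-transitive graph of degree $r$ has connectivity at least $2r/3$~\cite{watkins}.

The reduction behind Theorem~\ref{thm:main} uses only the size of the pattern.

\begin{theorem}\label{thm:gap}
There are computable functions $c,f$ and a randomized algorithm with the following property.
Given an instance of \MC with $k\ge 2$ classes of size $n$, and any integer $m\ge c(k)$, it outputs in time $f(m)n^{\Oh(1)}$ a graph $H$ such that, with probability at least $2/3$:
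\begin{itemize}
\item for a yes-instance, $H$ contains $K_m$;
\item for a no-instance, $H$ has no $c(k)$-connected subgraph $F$ with $(1-1/c(k))m\le |V(F)|\le m$.
\end{itemize}
\end{theorem}

The point is that $c(k)$ does not depend on $m$.
By comparison, Lin's reduction~\cite{lin-biclique} balances a biclique by adding vertices adjacent to a whole side of the host, so its no-instances have large highly connected subgraphs.

The proof has three parts.
\begin{itemize}
\item Section~\ref{sec:thin} concerns graphs with a family of large cliques, called cells, that interact only weakly. We show that after random thinning, every small highly connected subgraph lies in one cell. The thinning needs only limited independence.
\item Section~\ref{sec:points} provides two point sets in $\F_q^{2b}$. The first meets each totally isotropic subspace at most once, so a subspace can select a value for a variable. The second meets each $b$-dimensional subspace in a curve, on which we control the largest number of zeros of a polynomial almost exactly.
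\item Section~\ref{sec:host} builds the host. Its cells come from the maximal totally isotropic subspaces. Each cell selects one assignment and has room for a fixed number of vertices per satisfied constraint.
\end{itemize}

Several ingredients have earlier sources.
Lin~\cite{lin-biclique} introduced the use of algebraic graphs with a sharp threshold property in this context.
Thinning by random polynomials follows Bukh~\cite{bukh}, and random subgraphs of the orthogonality graph on isotropic vectors appear in the work of Conlon and Ferber~\cite{cf}.
Our second point set is the variety of Dvir and Lovett~\cite{dl}, and we count zeros on its curves by the weight-function method from coding theory~\cite{hlp}.
The first consists of lattice points on a sphere, in the spirit of Behrend~\cite{behrend} and of the ovoids of Conway, Kleidman and Wilson~\cite{ckw}.

In Section~\ref{sec:biclique} we apply the same hosts to \BB, which asks for the largest $s$ such that a given graph contains $K_{s,s}$.

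\begin{theorem}\label{thm:biclique}
For every constant $\alpha\ge3$, it is W[1]-hard under randomized reductions, with parameter $m$, to distinguish graphs that contain $K_m$ from graphs that do not contain $K_{s,s}$ for $s=\lceil m/\alpha\rceil$.
Hence approximating \BB within any constant factor is W[1]-hard under randomized reductions.
\end{theorem}

Larger factors were ruled out under Gap-ETH~\cite{gapeth}, which falls together with ETH, and under an average-case hypothesis on planted cliques~\cite{mrs}.
We know of no earlier constant-factor bound based on W[1].

These results leave three questions open.
They do not decide whether \SI has a $2^{\Oh(n)}$ time algorithm.
They do not prove all of Grohe's conjecture; for instance, they say nothing about patterns of bounded degree.
Finally, we have not derandomized the reductions.

\section{Preliminaries}

\paragraph{Notation}
We write $[k]=\{1,\dots,k\}$.
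Graphs are finite and simple, and subgraphs need not be induced.
A graph is \emph{$c$-connected} if it has more than $c$ vertices and stays connected after deleting any set of fewer than $c$ vertices.
The degree of a polynomial is its total degree.

\paragraph{W[1]-hardness}
We reduce from the following problem, which is W[1]-hard with parameter $k$~\cite{fhrv}.

\defproblem{\MC}{a graph with vertex set $[k]\times[n]$.}{is there an assignment $\sigma:[k]\to[n]$ such that the vertices $(i,\sigma(i))$ are pairwise adjacent?}

A \emph{randomized reduction} is a parameterized many-one reduction that uses random bits and, on each input, preserves the answer with probability at least $2/3$.
A problem that is W[1]-hard under such reductions has no fixed-parameter algorithm, unless every problem in W[1] has a bounded-error randomized one.
Our algorithms sample uniformly from finite sets.
Random bits simulate this with arbitrarily small error, and our probability bounds leave room for that error.

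\paragraph{Isotropic subspaces}
Let $q$ be an odd prime and $b$ a positive even integer.
Equip $V=\F_q^{2b}$ with the product $u\cdot v=\sum_j u_jv_j$.
A vector $u$ is \emph{isotropic} if $u\cdot u=0$.
A subspace $T$ is \emph{totally isotropic} if $T\subseteq T^\perp$.
It is a \emph{Lagrangian} if moreover $\dim T=b$, that is, $T=T^\perp$.
An \emph{isometry} is a linear bijection of $V$ that preserves the product.
As $b$ is even, $V$ is an orthogonal sum of hyperbolic planes, and the following facts are standard.

\begin{lemma}[see~\cite{taylor}]\label{lem:forms}
\leavevmode
\begin{enumerate}[(a)]
\item Every totally isotropic subspace is contained in a Lagrangian.
\item (Witt's theorem) Every product-preserving linear bijection between two subspaces of $V$ extends to an isometry.
\item If $T$ is totally isotropic of dimension $t<b$, then $T^\perp$ has $q^{2b-t-1}+q^b-q^{b-1}-1$ nonzero isotropic vectors. This number lies between $q^{2b-t-1}$ and $2q^{2b-t-1}$.
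\end{enumerate}
\end{lemma}

By (b), a uniformly random isometry can be sampled in time $q^{\Oh(b)}$: choose each column of its matrix uniformly among the vectors $u$ with $u\cdot u=1$ that are orthogonal to the previous columns.

\section{Overview}

Almost all the work goes into one graph, which depends only on $k$, $n$ and $m$.
The input instance is used only at the end, to delete some of its vertices.

\begin{definition}
In a \emph{$(k,n)$-labeled graph}, every vertex has a \emph{type} in $[k]^2$ and a \emph{label} in $[n]^2$.
A subgraph \emph{agrees} with an assignment $\sigma:[k]\to[n]$ if, for all $i,j$, each of its vertices of type $(i,j)$ has label $(\sigma(i),\sigma(j))$.
\end{definition}

\begin{lemma}\label{lem:host}
There are computable functions $c,f$ with $c(k)\ge 2k^2$, and a randomized algorithm that, given $k\ge2$, $n\ge1$ and $m\ge c(k)$, outputs a $(k,n)$-labeled graph $L$ in time $f(m)n^{\Oh(1)}$.
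For every fixed $\sigma:[k]\to[n]$, with probability at least $3/4$ both of the following hold.
\begin{enumerate}[(i)]
\item $L$ has a clique that agrees with $\sigma$ and has at least $m/k^2$ vertices of each type.
\item Every $c(k)$-connected subgraph of $L$ on at most $m$ vertices agrees with some assignment and has at most $(1+\frac1{2k^2})\,m/k^2$ vertices of each type.
\end{enumerate}
\end{lemma}

The first two theorems follow quickly from this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Construct $L$.
Whenever $i\ne j$ and the input vertices $(i,a)$ and $(j,a')$ are nonadjacent, delete from $L$ all vertices of type $(i,j)$ and label $(a,a')$.
Let $H$ be the remaining graph.

If $\sigma$ is a solution, then the clique given by (i) has at least $m$ vertices, and none of them is deleted.

Suppose there is no solution and (ii) holds.
Let $F$ be a $c(k)$-connected subgraph of $H$ on at most $m$ vertices.
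It agrees with some assignment $\tau$.
As $\tau$ is not a solution, there are $i\ne j$ such that $(i,\tau(i))$ and $(j,\tau(j))$ are nonadjacent.
Thus $F$ has no vertex of type $(i,j)$, and
\[
|V(F)|\le\Bigl(1-\frac1{k^2}\Bigr)\Bigl(1+\frac1{2k^2}\Bigr)m<\Bigl(1-\frac1{2k^2}\Bigr)m\le\Bigl(1-\frac1{c(k)}\Bigr)m. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given an instance of \MC, enumerate $\mathcal G$ until a nearly $c(k)$-connected graph $G$ appears.
This takes time bounded by a computable function of $k$.
Let $m>c(k)$ be the size of a largest component of $G$, and let $H$ be given by Theorem~\ref{thm:gap}.
The host is the disjoint union of $|V(G)|$ copies of $H$.

If $H$ contains $K_m$, we can embed each component of $G$ in its own copy of $H$.
Conversely, if the host contains $G$, then $H$ has a $c(k)$-connected subgraph with between $(1-1/c(k))m$ and $m$ vertices.
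So the answer is preserved with probability at least $2/3$.
\end{proof}

Sections~\ref{sec:thin} and~\ref{sec:points} are independent of each other.
Section~\ref{sec:host} combines them to prove Lemma~\ref{lem:host}.

\section{Thinning a system of cliques}\label{sec:thin}

This section is purely combinatorial.
We isolate the properties of orthogonality graphs that force a highly connected subgraph into one clique.

\begin{definition}
A \emph{$(q,B,\lambda)$-system} is a graph $\Gamma$ together with a nonempty family of cliques, called \emph{cells} and regarded as vertex sets, such that:
\begin{enumerate}[(S1)]
\item there are at most $q^B$ vertices and at most $q^B$ cells, and each cell has at most $\lambda q$ vertices;
\item two distinct cells share at most $\lambda$ vertices, and a vertex outside a cell has at most $\lambda$ neighbors in it;
\item a set of more than $\lambda$ vertices that is not contained in a cell has at most $\lambda$ common neighbors.
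\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:thin}
There are computable functions $c_0(B,\lambda,\rho)$ and $\Phi(B,\lambda,\rho,d)$ of positive integers with the following property.
Let $\Gamma$ be a $(q,B,\lambda)$-system.
Let $R$ be a random set of its vertices such that, for every $s\le d+1$, any $s$ distinct vertices all lie in $R$ with probability at most $q^{-s}$.
Then, with probability at least $1-\Phi/q$, every $c_0$-connected subgraph of $\Gamma[R]$ on at most $\rho d$ vertices lies in a cell.
\end{lemma}

Note that $c_0$ does not depend on $d$, and that the subgraphs may be $\rho$ times larger than the range of independence.
We will need both features.

\begin{proof}
Put $m=\rho d$ and
\[
K=3B\rho,\qquad \eps=\frac1{3K},\qquad \pi=\frac{\eps}{8B},\qquad t=\frac{40\lambda}{\pi},\qquad t'=t+\lambda+1,\qquad c_0=3t'.
\]

\medskip\noindent\textbf{Descriptions.}
A \emph{description} is a list of at most $2m$ distinct vertices and cells, each added by one of the following rules.
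\begin{enumerate}[(R1)]
\item At cost $B$, add any vertex or cell.
\item At cost $1$, add a vertex of a listed cell.
\item At cost $0$, add a common neighbor of a set of more than $\lambda$ listed vertices, provided that this set is not contained in any cell of $\Gamma$.
\item At cost $0$, add a vertex of a listed cell $U$ that is adjacent to a listed vertex outside $U$.
\end{enumerate}
By (S1)--(S3), the four rules offer at most $2q^B$, $2m\lambda q$, $2^{2m}\lambda$ and $4m^2\lambda$ choices, respectively.
So there are at most $\Phi_0q^s$ descriptions of total cost $s$, where $\Phi_0$ is computable from $m$ and $\lambda$.
For $s\le d$, a fixed description contains more than $s$ vertices of $R$ with probability at most $2^{2m}q^{-s-1}$.
Put $\Phi=(d+1)2^{2m}\Phi_0$.
With probability at least $1-\Phi/q$,
\begin{equation}\label{eq:star}
\text{every description of cost $s\le d$ contains at most $s$ vertices of $R$.}
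\end{equation}
We fix a set $R$ that satisfies~\eqref{eq:star}, and derive the conclusion from this alone.

\medskip\noindent\textbf{Scattered vertices and rich cells.}
Let $T\subseteq R$ with $|T|\le m$.
A vertex $v\in T$ is \emph{scattered in $T$} if, for every cell $U$, it has at least $t$ neighbors in $T\setminus U$.
A cell is \emph{rich in $T$} if it contains at least $2t'$ vertices of $T$.

\begin{claim}\label{cl:scattered}
At most $\eps|T|$ vertices are scattered in $T$.
\end{claim}

\begin{proof}
Form two independent samples $S_1,S_2\subseteq T$, each taking every vertex independently with probability $\pi$, and let $S=S_1\cup S_2$.
By Chebyshev's inequality, a sample contains at most $\lambda$ out of $t$ given vertices of $T$ with probability at most $4/(\pi t)\le 1/10$.

Let $v$ be scattered.
With probability at least $9/10$ it has more than $\lambda$ neighbors in $S_1$.
By (S2), at most one cell contains all these neighbors.
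If there is such a cell, then with probability at least $9/10$ the sample $S_2$ contains a neighbor of $v$ outside it.
So, with probability at least $4/5$, the neighbors of $v$ in $S$ number more than $\lambda$ and do not lie in one cell.
In this case call $v$ \emph{pinned}.

Let $a$ be the number of scattered vertices.
By Markov's inequality, fewer than $a/2$ of them are pinned with probability at most $2/5$, and $|S|>4\pi|T|$ with probability at most $1/2$.
Fix an outcome in which neither happens.
List $S$ by (R1), and then the pinned vertices outside $S$ by (R3).
This description contains at least $a/2$ vertices of $R$, and its cost is $B|S|\le\eps|T|/2\le d$.
Now~\eqref{eq:star} gives $a\le\eps|T|$.
\end{proof}

\begin{claim}\label{cl:rich}
At most $|T|/t'\le\eps|T|$ cells are rich in $T$.
\end{claim}

\begin{proof}
Start with $T'=T$ and with the family $\mathcal D$ of rich cells.
As long as possible, remove from $T'$ a vertex that lies in at most one cell of $\mathcal D$, or remove from $\mathcal D$ a cell with fewer than $t'$ vertices in $T'$.

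At the end, every $v\in T'$ lies in two cells with at least $t'$ vertices of $T'$ each.
Given any cell $U$, one of these two differs from $U$.
By (S2), it contains at least $t'-\lambda-1=t$ neighbors of $v$ in $T'\setminus U$.
So all vertices of $T'$ are scattered in $T'$.
Claim~\ref{cl:scattered}, applied to $T'$, forces $T'=\emptyset$, and hence $\mathcal D=\emptyset$.

Each rich cell therefore lost more than $t'$ vertices while it belonged to $\mathcal D$.
The removal of a vertex affects at most one current member of $\mathcal D$, which gives the bound.
\end{proof}

\medskip\noindent\textbf{A smallest cover.}
Let $F$ be a $c_0$-connected subgraph of $\Gamma[R]$ on at most $m$ vertices.
A \emph{cover} is a pair $(\C,X)$, where $\C$ is a family of cells and $X\subseteq V(F)$, such that every vertex of $F$ lies in $X$ or in a cell of $\C$.
Choose a cover that minimizes $p=|\C|+|X|$.
Then $1\le p\le m$.

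\begin{claim}\label{cl:boundary}
There is a set $T$ with $X\subseteq T\subseteq V(F)$ and $|T|\le Kp$ such that, whenever a vertex of $V(F)\setminus T$ lies in a cell $U\in\C$, all its neighbors in $F$ lie in $U$.
\end{claim}

\begin{proof}
If $Kp\ge m$, take $T=V(F)$.
Otherwise $3Bp<d$.
List $\C$ and $X$ by (R1), at cost $Bp$.
Then repeat the following round as long as some cell $U\in\C$ contains an unlisted vertex $v$ of $F$ that has a neighbor $u$ in $F$ outside $U$.
If $u$ is unlisted, then it lies in a cell of $\C$, and we add it by (R2).
In either case we then add $v$ by (R4).

A round adds one vertex at cost $0$, or two vertices at cost $1$.
After $Bp+1$ rounds the number of listed vertices would exceed the cost, while the cost would be at most $2Bp+1\le d$.
This contradicts~\eqref{eq:star}.
So the process stops after at most $Bp$ rounds.
The set $T$ of listed vertices then has size at most $p+2Bp\le Kp$, and the stopping condition is the required property.
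\end{proof}

Suppose that no cell contains $V(F)$, and take $T$ from Claim~\ref{cl:boundary}.
Consider a vertex $v\in V(F)\setminus T$ and a cell $U\in\C$ that contains it.
In $F$, the set $T\cap U$ separates $(V(F)\cap U)\setminus T$ from $V(F)\setminus U$, and both of these sets are nonempty.
Hence $|T\cap U|\ge c_0$, so $U$ is rich in $T$.
Thus every vertex of $V(F)\setminus T$, and every neighbor in $F$ of such a vertex, lies in a rich cell.

Let $\C'$ be the family of cells rich in $T$, and let $X'$ be the set of vertices of $F$ that lie in none of them.
By the previous paragraph, a vertex $v\in X'$ belongs to $T$ and has at least $c_0=3t'$ neighbors in $T$.
Any cell contains fewer than $2t'$ of these neighbors: if it contains $v$ then it is not rich, and otherwise (S2) applies.
So $v$ is scattered in $T$.
By Claims~\ref{cl:scattered} and~\ref{cl:rich}, the cover $(\C',X')$ satisfies
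\[
|\C'|+|X'|\le 2\eps|T|\le 2\eps Kp<p .
\]
This contradicts the choice of $(\C,X)$.
\end{proof}

\section{Choosing the points}\label{sec:points}

From now on, $k\ge2$, $b=6k+8$, $B=2b^2$ and $V=\F_q^{2b}$, where $q\ge(8b)^3$ is a prime with $q^k\ge n$.
The proofs of statements marked with $(\spadesuit)$ are in Appendix~\ref{app:points}.

\paragraph{Points that carry values}
We first need many isotropic vectors, no two of which lie in a common Lagrangian.

\begin{lemma}\label{lem:ovoid}
In time $q^{\Oh(b)}$ one can sample $nq^k$ nonzero isotropic vectors of $V$ such that, with probability at least $1-2/q$, no two of them are orthogonal and every subspace of dimension at most $b$ contains at most $B$ of them.
\end{lemma}

\begin{proof}
Let $h=\lfloor\sqrt{q/(2b)}\rfloor$, so that $h\ge q^{1/3}$.
We sample the vectors independently.
The first $2b-4$ coordinates are uniform in $[h]$.
By Lagrange's four-square theorem, we can complete them with four nonnegative integers so that the squares of all coordinates sum to exactly $q$.
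Modulo $q$, this vector is nonzero and isotropic.
Over the integers, two distinct vectors of this kind have a positive inner product, which is less than $q$ by the Cauchy--Schwarz inequality.
So they are not orthogonal in $V$.

Fix a subspace of dimension $b$.
Its projection to the first $2b-4$ coordinates has dimension at most $b$, and so contains at most $h^b$ points of $[h]^{2b-4}$.
A sample therefore lies in the subspace with probability at most $h^{4-b}\le q^{-2k-1}$.
There are at most $q^B$ subspaces of dimension $b$, and at most $q^{2k}$ samples.
Hence some subspace contains $B+1$ samples with probability at most $q^B(q^{2k}q^{-2k-1})^{B+1}=1/q$.
Some two samples coincide with probability at most $q^{4k}h^{4-2b}\le1/q$.
\end{proof}

Each variable will get its own randomly rotated copy of this set.
The next lemma lets us choose mutually orthogonal vectors from different copies.

\begin{lemma}[$\spadesuit$]\label{lem:hit}
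Let $A$ be a set of $q^k$ pairwise nonorthogonal isotropic vectors, and let $T$ be a totally isotropic subspace of dimension at most $k$.
For a uniformly random isometry $g$, the set $g(A)$ meets $T^\perp$ with probability at least $1/4$.
\end{lemma}

\paragraph{Points that fill a cell}
Let $e_1>e_2>\dots>e_{2b}$ be the first $2b$ odd primes in decreasing order, and put
\[
\mu=e_1e_2\cdots e_{b-1},\qquad \eta=e_1+e_2+\dots+e_{b-1}.
\]
For $\gamma\in\F_q^{b-1}$, let $Y\subseteq V$ be the set of common zeros of the polynomials
\begin{equation}\label{eq:variety}
\sum_{j=1}^{2b} j^{\,i}\,y_j^{e_j}-\gamma_i,\qquad i=1,\dots,b-1.
\end{equation}
Let $W$ be a subspace of dimension $b$.
A polynomial on $V$ restricts to a polynomial in $b$ linear coordinates of $W$.
We call it \emph{trivial on $W$} if this restriction lies in the ideal generated by the restrictions of~\eqref{eq:variety}.
We call $W$ \emph{transversal} if its projection to the first $b$ coordinates is injective.
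Let $\mathcal P_d$ be the space of polynomials on $V$ of degree at most $d$.

\begin{lemma}\label{lem:curve}
For every $\gamma$ and every subspace $W$ of dimension $b$, the following hold.
\begin{enumerate}[(a)]
\item A polynomial in $\mathcal P_d$ that is not trivial on $W$ has at most $d\mu$ zeros in $W\cap Y$.
\item A polynomial in $\mathcal P_2$ is trivial on $W$ only if its restriction to $W$ is zero.
\item The polynomials in $\mathcal P_d$ that are trivial on $W$ form a subspace of codimension at least $d+1$. If $W$ is transversal and $d\ge\eta$, the codimension is greater than $(d-\eta)\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j_1<\dots<j_b$ be the indices $j$ for which $y_j$, as a function on $W$, is not a linear combination of $y_1,\dots,y_{j-1}$.
We use $x_s=y_{j_s}$ as coordinates on $W$.
Put $d_s=e_{j_s}$ and $D=d_1\cdots d_b$.
Give $x_s$ the weight $D/d_s$, and extend weights additively to monomials.
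The largest weight of a variable is $d_1\cdots d_{b-1}\le\mu$.

Any other coordinate $y_j$ is a linear combination of those $x_s$ with $j_s<j$, and these satisfy $d_s>e_j$.
So all monomials of $y_j^{e_j}$ have weight less than $D$.
The $i$-th polynomial of~\eqref{eq:variety} therefore restricts to $\sum_s j_s^{\,i}x_s^{d_s}$ plus terms of weight less than $D$.
All $(b-1)\times(b-1)$ minors of the matrix $(j_s^{\,i})$ are nonzero, by the Vandermonde formula and $q>2b$.
By Cramer's rule, the restrictions generate the same ideal $I$ as polynomials of the form
\[
x_s^{d_s}-\kappa_sx_b^{d_b}-r_s,\qquad s=1,\dots,b-1,
\]
where $\kappa_s\neq0$ and all monomials of $r_s$ have weight less than $D$.

Order monomials by weight, and break ties lexicographically with $x_1>\dots>x_b$.
The leading monomials $x_s^{d_s}$ are pairwise coprime, so these generators form a Gr\"obner basis~\cite{clo}.
Hence the \emph{standard} monomials $x_1^{a_1}\cdots x_b^{a_b}$, with $a_s<d_s$ for all $s<b$, form a basis of $Q=\F_q[x_1,\dots,x_b]/I$.

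All monomials of degree at most $2$ are standard, which gives (b).
So are $1,x_b,\dots,x_b^d$, which gives the first part of (c).
If $W$ is transversal, then $d_s=e_s$ for all $s$.
In that case the $(d-\eta+1)\mu$ standard monomials with $a_b\le d-\eta$ have degree at most $d$, which gives the second part.

It remains to prove (a).
Standard monomials have distinct weights, since the weight modulo $d_s$ determines $a_s$ for each $s<b$.
Define the weight of a nonzero element of $Q$ as the largest weight of a standard monomial occurring in it.
By repeatedly replacing $x_s^{d_s}$ with $\kappa_sx_b^{d_b}+r_s$, we turn any monomial into a nonzero multiple of a standard monomial of the same weight, plus terms of smaller weight.
Consequently weights add under multiplication in $Q$, and the set $\Sigma$ of weights of standard monomials is closed under addition.

Let $P\in\mathcal P_d$ be nontrivial on $W$.
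Its image in $Q$ is nonzero and has some weight $w\le d\mu$.
If $w=0$, this image is a nonzero constant, and $P$ has no zeros in $W\cap Y$.
Otherwise, the ideal $PQ$ has an element of every weight in $w+\Sigma$.
So $Q/PQ$ is spanned by the standard monomials with weights in $\Sigma\setminus(w+\Sigma)$.
As $w\in\Sigma$, this set has at most one element in each residue class modulo $w$.
Thus $\dim Q/PQ\le w$.
Evaluation maps $Q/PQ$ onto the space of all functions on the zero set of $P$ in $W\cap Y$, so there are at most $w$ zeros.
\end{proof}

We record two consequences.
Applying (a) and (b) to the $q$ polynomials $x_b-a$ gives
\begin{equation}\label{eq:size}
|W\cap Y|\le\mu q\quad\text{whenever }\dim W=b.
\end{equation}
Moreover,
\begin{equation}\label{eq:few}
\text{a non-Lagrangian subspace of dimension at most $b$ has at most $2\mu$ isotropic points of $Y$.}
\end{equation}
If the dimension is $b$, this follows by applying (a) and (b) to $y\cdot y$.
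If it is smaller, extend the subspace to a subspace $W$ of dimension $b$, and use a linear form that vanishes on the former but not on $W$.

The bound in Lemma~\ref{lem:curve}(a) is nearly attained, with a probability that does not tend to zero as $q$ grows.

\begin{lemma}[$\spadesuit$]\label{lem:roots}
Let $d>\eta$ and $\ell=(d-\eta)\mu$, and suppose that $q\ge\max\{4d\mu,\,2(4\mu)^\ell\}$.
Let $W$ be transversal with $|W\cap Y|\ge q/2$.
Then a uniformly random $P\in\mathcal P_d$ has at least $\ell$ zeros in $W\cap Y$ with probability at least $\frac12(4d\mu)^{-\ell}$.
\end{lemma}

\section{From assignments to cliques}\label{sec:host}

We now prove Lemma~\ref{lem:host}.
A vertex of the host will consist of two vectors that carry its label and one point of $Y$.
The degree of the thinning polynomials plays two roles: it fixes how many vertices a cell can hold, and it supplies the independence needed in Lemma~\ref{lem:thin}.

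\begin{proof}[Proof of Lemma~\ref{lem:host}]
\textbf{Parameters.}
The numbers $b,B,\mu,\eta$ of Section~\ref{sec:points} depend only on $k$.
So do
\[
\lambda=2\mu k^2B^2,\qquad \rho=k^2\mu,\qquad c(k)=\max\{c_0(B,\lambda,\rho),\ 2k^4(\eta+1)\mu,\ \rho B\}.
\]
Given $m\ge c(k)$, put $d=\eta+\lceil m/\rho\rceil$ and $\ell=(d-\eta)\mu$.
Then $d\ge B$, $m\le\rho d$, and
\begin{equation}\label{eq:capacity}
\frac m{k^2}\le\ell\le d\mu\le\frac m{k^2}+(\eta+1)\mu\le\Bigl(1+\frac1{2k^2}\Bigr)\frac m{k^2}.
\end{equation}
Let $q$ be the least prime that is at least $\max\{n^{1/k},q_0\}$.
Here $q_0$ is computable from $m$ and large enough for Section~\ref{sec:points} and for the error bound at the end of this proof.

Sample the vectors of Lemma~\ref{lem:ovoid} and split them into sets $A_1,\dots,A_n$ of size $q^k$.
Until the last step of the proof, we assume that the conclusion of that lemma holds.

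\medskip\noindent\textbf{The system of cliques.}
Choose independent uniformly random isometries $g_1,\dots,g_k$ and a uniformly random $\gamma\in\F_q^{b-1}$.
Let $Z_i=g_i(A_1\cup\dots\cup A_n)$, and say that the vectors of $g_i(A_a)$ have \emph{value} $a$ in $Z_i$.
A Lagrangian contains at most one vector of each $Z_i$.

The vertices of $\Gamma$ are the tuples $v=(i,j,z,z',y)$ with $i,j\in[k]$, $z\in Z_i$, $z'\in Z_j$ and $y\in Y$, for which the span $\langle v\rangle$ of $z,z',y$ is totally isotropic.
The type of $v$ is $(i,j)$, and its label is the pair of values of $z$ and $z'$.
Distinct vertices $u,v$ are adjacent if $\langle u\rangle$ and $\langle v\rangle$ are orthogonal.
We say that $v$ \emph{lies in} a subspace $W$ if $\langle v\rangle\subseteq W$.
For each Lagrangian $U$, the vertices lying in $U$ form a clique, and these cliques are the cells.

\begin{claim}
$\Gamma$ is a $(q,B,\lambda)$-system.
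\end{claim}

\begin{proof}
There are at most $k^2q^{6b}\le q^B$ vertices and at most $q^B$ Lagrangians.
By~\eqref{eq:size}, a cell has at most $k^2\mu q\le\lambda q$ vertices.
This gives (S1).

By Lemma~\ref{lem:ovoid} and~\eqref{eq:few}, at most $k^2\cdot B^2\cdot2\mu=\lambda$ vertices lie in any non-Lagrangian subspace of dimension at most $b$.
Two distinct Lagrangians intersect in such a subspace.
If $v$ does not lie in a Lagrangian $U=U^\perp$, then its neighbors lying in $U$ lie in $U\cap\langle v\rangle^\perp$, which is a proper subspace of $U$.
This gives (S2).

Finally, take more than $\lambda$ vertices that are not contained in a cell, and let $W$ be the sum of their spans.
Then $W$ is not a Lagrangian, so $\dim W>b$ by the bound above.
All their common neighbors lie in $W^\perp$, whose dimension is less than $b$.
This gives (S3).
\end{proof}

\medskip\noindent\textbf{Thinning.}
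For each tuple $(i,j,z,z')$, choose an independent uniformly random polynomial $P_{i,j,z,z'}\in\mathcal P_d$.
Let $R$ be the set of vertices $(i,j,z,z',y)$ with $P_{i,j,z,z'}(y)=0$, and let $L_0=\Gamma[R]$.

\begin{claim}\label{cl:sound}
$L_0$ satisfies (ii) with probability at least $1-(\Phi+k^2)/q$, where $\Phi=\Phi(B,\lambda,\rho,d)$.
\end{claim}

\begin{proof}
Fix the isometries and $\gamma$.
Given at most $d+1$ distinct points, a product of at most $d$ affine forms vanishes on all of them except any chosen one.
So a uniformly random element of $\mathcal P_d$ takes independent uniform values at these points.
Hence any $s\le d+1$ distinct vertices all lie in $R$ with probability $q^{-s}$.
By Lemma~\ref{lem:thin}, except with probability $\Phi/q$, every $c(k)$-connected subgraph $F$ of $L_0$ on at most $m$ vertices lies in a Lagrangian.

Consider a Lagrangian $U$, and let $z_i$ be the unique vector of $U\cap Z_i$, if there is one.
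Let $\tau(i)$ be its value, or $1$ if there is none.
Every vertex of type $(i,j)$ lying in $U$ has the form $(i,j,z_i,z_j,y)$ with $y\in U\cap Y$.
So the cell of $U$ agrees with $\tau$.
By Lemma~\ref{lem:curve}(a), at most $d\mu$ of its vertices of type $(i,j)$ belong to $R$, unless $P_{i,j,z_i,z_j}$ is trivial on $U$.
By Lemma~\ref{lem:curve}(c), the probability that this exception occurs for some $U,i,j$ is at most $q^Bk^2q^{-d-1}\le k^2/q$.
Together with~\eqref{eq:capacity}, this proves the claim.
\end{proof}

\begin{claim}\label{cl:complete}
For each $\sigma$, the graph $L_0$ satisfies (i) with probability at least
\[
\theta=4^{-k}\cdot\frac12\cdot\frac1{2\mu}\cdot\Bigl(\frac12(4d\mu)^{-\ell}\Bigr)^{k^2}.
\]
\end{claim}

\begin{proof}
Reveal $g_1,\dots,g_k$ in turn.
At step $i$, apply Lemma~\ref{lem:hit} to $A_{\sigma(i)}$ and the span of the vectors chosen so far.
With probability at least $4^{-k}$ we obtain pairwise orthogonal vectors $z_i\in g_i(A_{\sigma(i)})$.
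By Lemma~\ref{lem:forms}(a), they lie in a Lagrangian $U$.

We want this Lagrangian to be transversal.
Let $g$ be one more independent random isometry.
It sends each nonzero vector of $U$ to a uniformly random nonzero isotropic vector.
There are at least $q^{2b-1}$ such vectors, and at most $2q^{b-1}$ of them vanish on the first $b$ coordinates.
As $U$ has at most $2q^{b-1}$ one-dimensional subspaces, $g(U)$ fails to be transversal with probability at most $4/q\le1/2$.
The tuples $(gg_1,\dots,gg_k)$ and $(g_1,\dots,g_k)$ have the same distribution.
So, with probability at least $4^{-k}/2$, some transversal Lagrangian $U$ contains vectors $z_i\in g_i(A_{\sigma(i)})$ for all $i$.
Fix such isometries and such a $U$.

Over the choice of $\gamma$, the expectation of $|U\cap Y|$ is $q^b/q^{b-1}=q$.
By~\eqref{eq:size}, we have $|U\cap Y|\ge q/2$ with probability at least $1/(2\mu)$.
Fix such a $\gamma$, and apply Lemma~\ref{lem:roots} to the $k^2$ independent polynomials $P_{i,j,z_i,z_j}$.
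With probability at least the last factor of $\theta$, each has at least $\ell\ge m/k^2$ zeros in $U\cap Y$.
The vertices of $R$ lying in $U$ then form the required clique.
\end{proof}

\medskip\noindent\textbf{Repetition.}
Let $L$ be the disjoint union of $N=\lceil3/\theta\rceil$ independent samples of $L_0$, all using the same sets $A_1,\dots,A_n$.
By Claim~\ref{cl:complete}, property (i) fails with probability at most $e^{-3}$.
A connected subgraph of $L$ lies in one sample, so by Claim~\ref{cl:sound} property (ii) fails with probability at most $N(\Phi+k^2)/q$.
The sampling in Lemma~\ref{lem:ovoid} fails with probability at most $2/q$.
Neither $N$ nor $\Phi$ depends on $q$ or $n$, and $k\le m$.
So a sufficiently large $q_0$, computable from $m$, makes the total error less than $1/4$.

The construction enumerates $q^{\Oh(b)}$ tuples and pairs of tuples, evaluates polynomials whose number of terms is bounded in terms of $m$, and is repeated $N$ times.
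By Bertrand's postulate $q\le4q_0n^{1/k}$.
Since $b\le10k$, we get $q^b\le(4q_0)^bn^{10}$.
The running time is therefore $f(m)n^{\Oh(1)}$ for a computable $f$.
\end{proof}

\section{From \textsc{Clique} to \BB}\label{sec:biclique}

Property (ii) limits how many vertices of one type a large biclique can use.
This lets us transfer the following theorem of Lin from cliques to bicliques.

\begin{theorem}[\cite{lin-clique}]\label{thm:lin}
Given a graph $G_0$ and a parameter $k_0$, it is W[1]-hard to distinguish the case that $G_0$ has a clique on $k_0$ vertices from the case that all its cliques have fewer than $k_0/2$ vertices.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:biclique}]
Let $(G_0,k_0)$ be an instance as in Theorem~\ref{thm:lin}, with $k_0\ge2$.
Fix a constant $r$ with $2(3/4)^r\le1/\alpha$.
Put $k=k_0^r$ and $n=|V(G_0)|^r$, and identify $[k]$ with $[k_0]^r$ and $[n]$ with $V(G_0)^r$.
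Let $m=\lceil\alpha\, c(k)\rceil$, and construct $L$ by Lemma~\ref{lem:host}.

A vertex of type $(I,J)$ and label $(a,a')$ makes the $r$ \emph{assertions} $(I_1,a_1),\dots,(I_r,a_r)$.
Two assertions $(i,u)$ and $(j,v)$ are \emph{compatible} if either $i=j$ and $u=v$, or $i\ne j$ and $uv\in E(G_0)$.
Obtain $H$ from $L$ by keeping an edge exactly when every assertion of one endpoint is compatible with every assertion of the other.

Suppose that $u_1,\dots,u_{k_0}$ form a clique in $G_0$, and let $\sigma(I)=(u_{I_1},\dots,u_{I_r})$.
All assertions made in the clique given by (i) have the form $(i,u_i)$.
So this clique keeps all its edges, and $H$ contains $K_m$.

Now suppose that all cliques of $G_0$ have fewer than $k_0/2$ vertices, that (ii) holds, and that $H$ contains a copy of $K_{s,s}$ with $s=\lceil m/\alpha\rceil$.
This copy is $c(k)$-connected and has at most $m$ vertices, so it has at most $2m/k^2$ vertices of each type.
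Let $X_1,X_2\subseteq[k_0]$ be the sets of indices that occur in the assertions of its two sides.
For $i\in X_1\cap X_2$, compatibility forces all these assertions with index $i$ to name the same vertex $u_i$.
It also forces the vertices $u_i$ to be pairwise adjacent.
Hence $|X_1\cap X_2|<k_0/2$, and we may assume that $|X_1|<3k_0/4$.
The first side uses only types $(I,J)$ with $I\in X_1^r$, so
\[
s\le|X_1|^r\cdot k\cdot\frac{2m}{k^2}<2\Bigl(\frac34\Bigr)^rm\le\frac m\alpha ,
\]
a contradiction.

The statement about approximation follows because $K_m$ contains a balanced biclique with sides of size $\lfloor m/2\rfloor$, and $\alpha$ is arbitrary.
\end{proof}

\appendix

\section{Missing proofs from Section~\ref{sec:points}}\label{app:points}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
Let $t=\dim T$.
By Lemma~\ref{lem:forms}(b), for each $z\in A$ the vector $g(z)$ is a uniformly random nonzero isotropic vector.
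By Lemma~\ref{lem:forms}(c), it lies in $T^\perp$ with some probability $p\ge q^{-t}/2$, which does not depend on $z$.

Let $z'\in A\setminus\{z\}$ and $\beta=z\cdot z'\ne0$.
Condition on $g(z)=u$, where $u\in T^\perp$.
By Witt's theorem, $g(z')$ is uniform among the isotropic vectors of the affine hyperplane $M=\{x:u\cdot x=\beta\}$.
Partition $M$ into lines parallel to $u$.
Since $(x+au)\cdot(x+au)=x\cdot x+2a\beta$ for $x\in M$, each line has exactly one isotropic vector.
Also, each line is contained in $T^\perp$ or disjoint from it.
So the conditional probability that $g(z')\in T^\perp$ equals $|M\cap T^\perp|/|M|$, which is $0$ or $q^{-t}$.

Let $X=|g(A)\cap T^\perp|$.
Then $\Ex X=q^kp$ and, as $t\le k$,
\[
\Ex X^2\le q^kp\,(1+q^{k-t})\le2q^{2k-t}p .
\]
The second moment inequality gives $\Pr[X>0]\ge(\Ex X)^2/\Ex X^2\ge pq^t/2\ge1/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:roots}]
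Call an ordered tuple of points of $W\cap Y$ \emph{free} if the evaluations at these points are linearly independent functionals on $\mathcal P_d$.
The points of a free tuple are distinct.

The polynomials that vanish on a free tuple of length $s<\ell$ form a subspace of codimension $s$.
By Lemma~\ref{lem:curve}(c), one of them is nontrivial on $W$.
Every point of $W\cap Y$ at which this polynomial does not vanish extends the tuple to a free one.
By Lemma~\ref{lem:curve}(a), there are at least $q/2-d\mu\ge q/4$ such points.
So there are at least $(q/4)^\ell$ free tuples of length $\ell$.

Let $X$ be the number of these tuples on which $P$ vanishes.
Each contributes with probability $q^{-\ell}$, so $\Ex X\ge4^{-\ell}$.
By Lemma~\ref{lem:curve}(c), the polynomial $P$ is trivial on $W$ with probability at most $q^{-\ell-1}$.
By~\eqref{eq:size}, this event contributes at most $(\mu q)^\ell q^{-\ell-1}\le4^{-\ell}/2$ to $\Ex X$.
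When $P$ is nontrivial we have $X\le(d\mu)^\ell$.
Hence $\Pr[X>0]\ge\frac12(4d\mu)^{-\ell}$, and $X>0$ implies that $P$ has at least $\ell$ zeros in $W\cap Y$.
\end{proof}

\end{document}
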